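\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rk}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{\mathsf h}
\newcommand{\A}{\mathsf A}
\newcommand{\G}{\mathcal G}
\newcommand{\Pn}{\mathcal P_n}
\newcommand{\osc}{{\rm osc}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}
\title{\bf Large order asymptotics of primitive Feynman integrals in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We determine the asymptotic behaviour, as the loop number $L$ tends to infinity, of the sum of the periods of all primitive graphs of four dimensional $\phi^4$ theory. Their contribution to the beta function is equivalent to an explicit constant times $(L+1)!\,(L+1)^{7/2}$. This proves the growth conjectured from instanton calculus, and shows that the constant is $\sqrt e$ times the conjectured one. The proof attaches a scale parameter to each propagator and uses the partial sums that govern integrals with linear constraints to control these parameters uniformly in the graph.

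\section*{Introduction}
A Feynman integral without subdivergences has a simple pole whose residue, called its period, is independent of the renormalisation scheme. This paper is concerned with the sum of all the periods of $\phi^4$ theory at a large loop order.

A $4$-regular graph $G$ with $n\geq5$ vertices is {\it primitive} if at least six edges leave every set of vertices $S$ with $2\leq|S|\leq n-2$. Removing any vertex gives a four point graph without subdivergences, with $L=n-2$ loops. Its period only depends on $G$ and reads \cite{Sc}
$$P(G)=\int_{\R^{4(n-3)}}\ \prod_{{\rm edges}\ ij}\frac1{|x_i-x_j|^{2}}\ \prod_{i=4}^n\frac{d^4x_i}{\pi^2},$$
where $x_1=0$, $|x_2|=1$, $x_3=\infty$ and the edges at $x_3$ are omitted. Up to the sign $(-1)^{L+1}$, primitive graphs contribute
$$\beta_L^{\rm prim}=48\,(L+2)\sum_{G\ {\rm primitive},\ n=L+2}\frac{P(G)}{|{\rm Aut}\,G|}$$
to the $L$ loop coefficient of the beta function. For example the only primitive graph with five vertices is complete, its period is $6\zeta(3)$, and $\beta_3^{\rm prim}=12\zeta(3)$.

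Lipatov's instanton calculus \cite{Li} is a formal saddle point method for the functional integral. For the full beta function in minimal subtraction it predicts $L$ loop coefficients of size
$$\overline\beta_L=\frac{144\,e^{-15/4-3\gamma}}{\pi^{3/2}\A^6}\,(L+1)!\,(L+1)^{7/2},$$
see \cite{MWB}, \cite{KP}. Here $\gamma$ is Euler's constant and $\A$ is Glaisher's constant. It is a longstanding conjecture that primitive graphs alone produce this behaviour, i.e.\ that $\beta^{\rm prim}_L\sim\overline\beta_L$; see \cite{KP}, \cite{Ba}, \cite{BT}. We settle this question.

\begin{thm}\label{thm:main}
As $L\to\infty$,
$$\beta_L^{\rm prim}\ \sim\ \frac{144\,e^{-13/4-3\gamma}}{\pi^{3/2}\A^6}\,(L+1)!\,(L+1)^{7/2}\ =\ \sqrt e\ \overline\beta_L.$$
\end{thm}

Thus the factorial, the exponential rate and the power of $L$ are as conjectured, whereas the constant is not. The probability that a random pairing of $4n$ half-edges is primitive tends to $e^{-15/4}$ \cite{Bo1}. An equivalent statement is therefore that the mean period, with weights $1/|{\rm Aut}\,G|$, is equivalent to
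$$3\sqrt{2/\pi}\ e^{1/2-3\gamma}\A^{-6}\ n^{5/2}\,(3/2)^n.$$

Earlier rigorous work concerns the exponential rate. Lipatov's rate was established on the lattice by Spencer \cite{Sn}, in two dimensions by Breen \cite{Br}, and in three by Magnen and Rivasseau \cite{MR}. In four dimensions, the factorial bound of de Calan and Rivasseau \cite{CR} was sharpened to an upper bound with Lipatov's rate in \cite{MNRS}; see also \cite{DFR}. To our knowledge no asymptotic equivalent had been proved in four dimensions. Recent work on $\beta_L^{\rm prim}$ itself is numerical, and reaches 18 loops in \cite{Ba} and 50 loops in \cite{Bo2}.

Our power counting resembles the treatment of integrals with linear constraints by Paycha \cite{P}, which builds on Hepp \cite{H} and Speer \cite{Sp}. Each radial factor receives its own parameter and the parameters are put in order. The exponents which then appear are partial sums of the orders of the factors, shifted by the dimension times a rank. In \cite{P} their zeros give the poles of a meromorphic extension, which is covariant and factorises over disjoint constraints. For a primitive graph these partial sums stay away from zero by a definite margin. We spend half of this margin on convergence. The other half bounds the total oscillation of the parameters along the graph, and this provides a scale at which the integral nearly factorises.

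Several ingredients come from elsewhere. Proposition \ref{prop:power} is a form of the uniform power counting theorem of \cite{FMRS}, which we reprove with the spare decay that we need. Bounding a Gaussian field by the sharp Sobolev inequality is the method of \cite{Li}, \cite{Sn}, \cite{MNRS}. Section 4 is modelled on concentration-compactness \cite{Ln}. Section 3 uses Laman's tight sets \cite{La}, and loops and double edges are removed by the sieve used for random regular graphs \cite{Bl}.

The paper has two parts. The first shows that configurations with a positive proportion of very short edges are negligible (Theorem \ref{thm:rare}). In the second, the long edges are generated by a finite dimensional Gaussian field and the short ones are summed as trees and cycles, which leaves an ordinary Laplace integral. Two constants are computed in the Appendix.

The following questions remain open.
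\begin{enumerate}
\item Does the full beta function in minimal subtraction behave like $\overline\beta_L$? We prove nothing about graphs with subdivergences. If the prediction is right, primitive graphs exceed the full answer by the factor $\sqrt e$.
\item Does the period of a random primitive graph, divided by its mean, have a limit law, as the data of \cite{BF} suggest?
\end{enumerate}

\section*{Table of contents}
\noindent{\bf Part 1: Uniform estimates for integrals with linear constraints}\\
1. Diagrams, periods and scales\\
2. Power counting\\
3. Completion of sparse diagrams\\
4. Short edges are rare\\[1mm]
{\bf Part 2: The sum over primitive diagrams}\\
5. Localisation of the Gaussian field\\
6. Trees and cycles\\
7. Negligible diagrams\\
8. The asymptotic formula

\section*{Part 1: Uniform estimates for integrals with linear constraints}
Throughout, $C$ and $c$ denote positive constants that may change from line to line. They are absolute unless they carry an index or we say otherwise.

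\section{Diagrams, periods and scales}
\subsection{Diagrams}
A {\it diagram} on a finite set of vertices is a partial pairing of labelled half-edges, four at each vertex. The pairs are the edges and the unpaired half-edges are the {\it legs}. A diagram without legs is {\it closed}. Let $\Pn$ be the set of primitive closed diagrams on $\{1,\dots,n\}$. They are simple, i.e.\ have no loops or double edges, and
\begin{equation}\label{eq:aut}
\beta^{\rm prim}_{n-2}=\frac{48\,n}{n!\,24^n}\sum_{G\in\Pn}P(G).
\end{equation}
Write $e(S)$ for the number of edges inside a set $S$ of vertices. A diagram is {\it sparse} if it has no loop and $e(S)\leq2|S|-3$ whenever $|S|\geq2$. Equivalently, it has no loop and every such $S$ has at least six half-edges not paired inside $S$.

Set $M(k)=(k/e)^{k/2}$ and $\h(\sigma)=-\sigma\log\sigma-(1-\sigma)\log(1-\sigma)$. For even $k$ we have $M(k)\leq(k-1)!!\leq\sqrt2M(k)$, and $(4n-1)!!\sim\sqrt2M(4n)$. We shall often use
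\begin{equation}\label{eq:entropy}
M(a)M(b)=M(a+b)\,e^{-\frac{a+b}2\h(\frac a{a+b})},\qquad\binom ns\leq e^{n\h(s/n)}.
\end{equation}

\subsection{Covariance}
Let $\mu$ be the uniform probability measure on the unit sphere $S^4\subset\R^5$ and let
$$K(x,y)=\frac4{3|x-y|^2}\ \geq\ \frac13.$$
This is the kernel of $2(-\Delta+2)^{-1}$. On harmonics of degree $l\geq0$ its eigenvalue and multiplicity are
$$\lambda_l=\frac2{(l+1)(l+2)},\qquad d_l=\frac{(l+1)(l+2)(2l+3)}6.$$
For a diagram $H$ let $K_H(x)$ be the product of $K$ over its edges. We use the same notation for other kernels. Integrals are taken with respect to $\mu$ in each variable.

Set $\widehat P(G)=(2/3)^nP(G)$ and $x_{ij}=x_i-x_j$. Since $G$ is $4$-regular, the measure $K_G\,d\mu^n$ is invariant under the M\"obius group. This group is transitive on triples, so stereographic projection gives
\begin{equation}\label{eq:three}
\int K_G\,d\mu(x_4)\cdots d\mu(x_n)=\frac{(8/3)^3\,\widehat P(G)}{(|x_{12}||x_{13}||x_{23}|)^4}.
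\end{equation}

View $S^4$ as the boundary of hyperbolic space $\mathbb H^5$ with origin $o$. For $n\geq3$ distinct points, the sum of their Busemann functions is
$$F_x(\exp_o(ta))=\sum_i\log(\cosh t-a\cdot x_i\,\sinh t),\qquad|a|=1.$$
It is strictly convex and proper. Its minimum point $b(x)$, the conformal barycentre \cite{DE}, is M\"obius equivariant. We set
$$y=\frac1{\sqrt n}\sum_ix_i,\qquad\Theta=\frac1n\sum_ix_ix_i^t,\qquad\G=\{x:\ |y|\leq2\}.$$

\begin{prop}\label{prop:gauge}
Let $B_n\subset\mathbb H^5$ be the ball of centre $o$ and radius $n^{-1/2}$. For $G\in\Pn$,
$$\int_{b(x)\in B_n}K_G=\frac{{\rm vol}\,B_n}{3\pi^2}\ \widehat P(G).$$
If $b(x)\in B_n$ then $|y|\leq1$. On $\G$, the difference $\sqrt n\,{\rm dist}(o,b(x))-\frac54|y|$ tends to $0$ uniformly as $n\to\infty$ and $\Theta\to I/5$.
\end{prop}
\pf The indicator functions of $b(x)\in B_n$ and of $b(x_1,x_2,x_3)\in B_n$ have the same integral over each orbit of the M\"obius group. The group is unimodular, so they have the same integral against any invariant measure. Now apply (\ref{eq:three}); the constant $1/3\pi^2$ is computed in the Appendix.

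The gradient of $F_x$ at $o$ is $-\sqrt n\,y$ and its Hessian is everywhere at most $n$, which gives the second claim. The third follows by convexity from
$$F_x(\exp_o(v/\sqrt n))=-v\cdot y+\tfrac12\,v\cdot(I-\Theta)v+O(|v|^3/\sqrt n).$$\eop

\subsection{Scales and Gaussian fields}
The kernel $q(x,y)=1-|x-y|^2/4=(1+x\cdot y)/2$ takes values in $[0,1]$ and is positive semidefinite of finite rank. The expansion $K=\frac13\sum_{j\geq0}q^j$ is a discrete Schwinger representation. We group it into {\it scales} $i\geq0$:
$$K^{(i)}=\frac13\sum_{j=4^i-1}^{4^{i+1}-2}q^j,\qquad K_J=\sum_{i<J}K^{(i)},\qquad R_J=K-K_J=K\,q^{4^J-1}.$$
All these kernels are nonnegative, positive semidefinite and rotation invariant. From $q\leq e^{-|x-y|^2/4}$ we get
\begin{equation}\label{eq:slice}
K^{(i)}\leq4^i,\qquad\int K^{(i)}(x,y)\,d\mu(y)\leq C4^{-i},\qquad K^{(0)}\geq\tfrac13,\qquad K_J\leq4^J.
\end{equation}

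We need two known facts about the norm $\|\psi\|_{H^1}^2=\langle\psi,K^{-1}\psi\rangle=\int(\psi^2+\frac12|\nabla\psi|^2)$.
\begin{itemize}
\item The sharp Sobolev inequality $\|\psi\|_4\leq\|\psi\|_{H^1}$ holds. The extremals of norm one are the $\pm f_p$, where $f_p(x)=\sqrt{1-|p|^2}/(1-p\cdot x)$ and $|p|<1$ \cite{Lb}.
\item If $\|\psi\|_{H^1}\leq1$ and $\|\psi\|_4\to1$, then the $H^1$ distance from $\psi$ to the set of these extremals tends to $0$ \cite{Ln}, \cite{BE}.
\end{itemize}

For $J\geq1$ let $\xi$ be a standard Gaussian vector in the finite dimensional range of $K_J$ in $L^2(\mu)$, and let $\varphi=K_J^{1/2}\xi$. By Wick's formula, $\E\prod_a\varphi(x_a)$ is the sum over all pairings of the indices $a$ of the products of $K_J$. Since $K_J\leq K$ as operators,
\begin{equation}\label{eq:field}
\|\varphi\|_4\leq\|\varphi\|_{H^1}\leq|\xi|,\qquad\|\varphi\|_\infty\leq2^J|\xi|,\qquad\E|\xi|^k\leq C_J(k+1)^{C_J}M(k).
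\end{equation}

\section{Power counting}
Let $H$ be a diagram whose edges carry scales $i_e\geq J$, and give its legs the scale $J$. The {\it oscillation} $\osc(i)$ is the sum, over the vertices, of the difference between the largest and the smallest scale at the vertex. For $t\geq1$ let $H_t$ be the diagram formed by the edges of scale at least $t$ and their endpoints.

\begin{prop}\label{prop:power}
Let $H$ be connected and sparse, with $s$ vertices and $m$ legs. For all $J\geq0$,
$$\sum_{i_e\geq J}2^{\osc(i)/6}\int\prod_eK^{(i_e)}\ \leq\ C^s\,2^{-J(m-4)}.$$
\end{prop}
\pf We may assume $s\geq2$. Choose a spanning tree greedily in decreasing order of scales, so that it spans each component of each $H_t$. Integrate along the tree and bound the other edges by their supremum. By (\ref{eq:slice}), the integral is at most $C^s2^{-N}$ with
$$N=\sum_{t\geq1}\ \sum_{\Gamma}\big(4(|\Gamma|-1)-2e_\Gamma\big)=\sum_{t\geq1}\sum_\Gamma(m_\Gamma-4).$$
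Here $\Gamma$ runs over the components of $H_t$, and has $e_\Gamma$ edges and $m_\Gamma$ legs. The summands are the partial sums mentioned in the Introduction.

The terms $t\leq J$ give $J(m-4)$. For $t>J$, sparsity gives $m_\Gamma\geq6$, hence $m_\Gamma-4\geq m_\Gamma/3$. A vertex with smallest scale $<t$ and largest scale $\geq t$ carries a leg of $H_t$. Thus $N\geq J(m-4)+\osc(i)/3$.

It remains to sum $2^{-\osc(i)/6}$. Explore $H$ starting from a leg. Give each edge as parent the edge or leg through which its first endpoint was reached. The differences of scale between the edges and their parents determine $i$, and their absolute values add up to at most $3\,\osc(i)$. The sum is therefore at most $(\sum_{d\in\mathbb Z}2^{-|d|/18})^{2s}$.\eop

The one point marginals of $(R_J)_H\,d\mu^s$ are multiples of $\mu$. If functions $f_1,\dots,f_m\geq0$ are attached to the legs, H\"older's inequality thus gives
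\begin{equation}\label{eq:holder}
\int(R_J)_H\prod_af_a\ \leq\ C^s\prod_{a\leq4}\|f_a\|_4\ \prod_{a>4}2^{-J}\|f_a\|_\infty.
\end{equation}

Given $J\geq1$, a {\it coloured} diagram $D$ is one whose edges are declared {\it high} or {\it low}. Its weight $w_D(x)$ is the product of $R_J$ over high edges and of $K_J$ over low edges. Summing over the colourings of $H$ gives back $K_H$. The {\it high part} of $D$ is obtained by unpairing the low edges. Its components, isolated vertices included, are the {\it high components}.

\begin{lem}\label{lem:coloured}
Let $f\geq0$ satisfy $\|f\|_4\leq\rho$ and $\|f\|_\infty\leq\vartheta2^J\rho$ with $\vartheta\leq1$. Consider the coloured diagrams on $s$ given vertices with $m$ legs and sparse high part, whose legs lie in at most $\nu$ high components. Then
$$\sum_D\int w_D\prod_{\rm legs}f\ \leq\ C_J\,C^s\,\vartheta^{(m-4\nu)_+}\,M(4s-m)\,\rho^m.$$
\end{lem}
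\pf Fix the $2k$ half-edges in high edges and the $p$ half-edges in low edges, in at most $3^{4s}$ ways. Fix the high edges, in at most $\sqrt2M(2k)$ ways. Sum over the low edges by Wick's formula and apply (\ref{eq:holder}) to each high component. At least $m-4\nu$ copies of $f$ are estimated in the supremum norm. We obtain $C^s\vartheta^{(m-4\nu)_+}\rho^m\,\E|\xi|^p$, and conclude by (\ref{eq:field}) and $M(2k)M(p)\leq M(4s-m)$.\eop

\section{Completion of sparse diagrams}
The constant in Proposition \ref{prop:power} is not sharp. To improve it on average, we compare sparse diagrams with closed ones. Set
$$z_n=\frac1{M(4n)}\sum_{G\in\Pn}\widehat P(G),\qquad\Lambda=\max\big(1,\limsup z_n^{1/n}\big),\qquad a(s,m)=\sum_H\int K_H,$$
where $H$ runs over the sparse diagrams on $\{1,\dots,s\}$ with $m$ legs.

\begin{prop}\label{prop:completion}
Assume $\Lambda<\infty$. For every $\e>0$ there is $B\geq1$ such that, for all $s$ and $m$,
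$$a(s,m)\leq B^m(\Lambda e^\e)^sM(4s-m).$$
\end{prop}
\pf {\it Reduction to $m\leq16$.} Call $S$ tight if $|S|\geq2$ and $e(S)=2|S|-3$. By sparsity, two tight sets with two common vertices have a tight union, and a tight set contains an edge at each of its vertices. A tight set carries at most six legs.

Pairing two legs destroys sparsity only if they lie at one vertex or in one tight set. Given a leg at $v$, the tight sets containing $v$ lie in at most three tight sets, one for each edge at $v$. So at most $15$ partners are forbidden for this leg.

If $m=16+2k$, we can thus add $k$ edges and preserve sparsity in at least $2^kk!$ ways, by always pairing the first remaining leg. Each resulting diagram comes from at most $\binom{2s}k$ diagrams. Since $K\geq1/3$,
\begin{equation}\label{eq:greedy}
a(s,16+2k)\leq\frac{(3s)^k}{k!^2}\,a(s,16).
\end{equation}

{\it The case $m\leq16$.} In the square grid on $(\mathbb Z/30)^2$, cut $m/2$ horizontal edges whose $m$ endpoints lie in distinct columns. This gives a fixed diagram with $m$ legs. Let $X$ be a nonempty set of at most $450$ of its vertices. Write $t(X)$ for the number of legs in $X$ and $\partial X$ for the number of edges leaving $X$. We claim that
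$$\partial X>t(X),\qquad\hbox{and}\qquad\partial X+t(X)\geq6\ \hbox{ if }|X|\geq2.$$
If $X$ contains a full column, it meets at least $15$ rows without containing them, so $\partial X\geq30-8$. The same holds with rows and columns exchanged. Otherwise, each column meeting $X$ contributes two edges to $\partial X$, and each row meeting $X$ contributes two to $\partial X+t(X)$. The claim follows.

Join these legs to those of a sparse diagram $H$ in a fixed order. The resulting closed diagram $G$ is primitive. Indeed, let $S=S_H\cup X$ have between $2$ and $n-2$ vertices. Passing to the complement, we may assume $|X|\leq450$. If $X$ is empty we use sparsity, and if $S_H$ is empty we use the second inequality. Otherwise at least $4+\partial X-t(X)\geq5$ edges leave $S$, hence six by parity.

Apply (\ref{eq:three}) with three grid vertices fixed, and bound $K$ below by $1/3$ on the edges outside $H$. This gives $\int K_H\leq C\widehat P(G)$. As $G$ determines $H$, we get $a(s,m)\leq Cs^Cz_{s+900}M(4s)$ for $m\leq16$.

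Finally, use (\ref{eq:greedy}), $M(4s)\leq(4s)^{m/2}M(4s-m)$ and $s^k/k!\leq(4/\e)^ke^{\e s/4}$. Constant factors can be absorbed in $B^m$, since $m\geq4$ when $s\geq1$.\eop

\section{Short edges are rare}
\begin{thm}\label{thm:rare}
For every $\delta>0$ and every sufficiently large $J$,
$$\sum_G\int_\G w_G=o(M(4n))\qquad(n\to\infty),$$
where $G$ runs over the coloured primitive diagrams in which more than $\delta n$ vertices carry a high edge.
\end{thm}

We show at the same time that $\Lambda=1$. Expand every propagator in scales. A {\it term} is a diagram $G\in\Pn$ with scales $(i_e)$, and its weight is $M(4n)^{-1}\int_\G\prod K^{(i_e)}$. By Proposition \ref{prop:gauge}, $z_n$ is at most $Cn^{5/2}$ times the total weight.

\subsection*{Step 1: Choice of a scale}
For $x\in\G$ and large $n$, at least five edges have length $\geq1/n$. Indeed, removing four edges from $G$ leaves a component with at least $n-1$ vertices. If all its edges were shorter than $1/n$, these points would lie within distance $1$ of one of them, and $|y|$ would exceed $2$.

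On those five edges $K\leq4n^2K^{(0)}$. At the cost of a factor $n^C$, and of changing the number of vertices of each $G_t$ by at most $10$, we may therefore consider only terms with five edges of scale $0$. Unpairing five edges of $G$ leaves a sparse diagram, since at least one of them misses any given vertex. In particular every $G_t$, $t\geq1$, is sparse.

Proposition \ref{prop:power} with $J=0$ now shows that $\Lambda<\infty$. It also gives an absolute constant $C_0$ such that the terms with $\osc(i)>C_0n$ have total weight $O(e^{-n})$. For the other terms, the numbers $m_t$ of legs of the $G_t$ satisfy
$$\sum_{t\geq1}m_t\leq3\,\osc(i)\leq3C_0n.$$
Fix $\e>0$, take $B$ from Proposition \ref{prop:completion}, and fix a large $t_0\geq\log B$. Since $\sum1/t$ diverges, there is $t_1$, independent of $n$, such that each of these terms has a scale $t$ with
\begin{equation}\label{eq:goodscale}
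t_0\leq t\leq t_1,\qquad t\,m_t\leq\e n.
\end{equation}

\subsection*{Step 2: Factorisation at this scale}
Let $W(t,s,m)$ be the total weight of the terms for which $G_t$ has $s$ vertices and $m$ legs, where (\ref{eq:goodscale}) holds. Sum over the edges of scale $<t$ by Wick's formula, dropping the conditions of primitivity and $x\in\G$. By (\ref{eq:field}),
\begin{equation}\label{eq:W}
W(t,s,m)\leq\binom ns\,a(s,m)\ \frac{2^{tm}\,\E|\xi|^{4(n-s)+m}}{M(4n)}.
\end{equation}
Write $o_\e$ for quantities that tend to $0$ with $\e$, uniformly in $t,s,m$. We have $(2^tB)^m\leq e^{2\e n}$. So Proposition \ref{prop:completion} and (\ref{eq:entropy}) give, for large $n$,
\begin{equation}\label{eq:W1}
W(t,s,m)\leq\Lambda^s\,e^{-n\h(s/n)+o_\e n}.
\end{equation}

\subsection*{Step 3: The case $s\geq0.9\,n$}
Here (\ref{eq:W1}) gains too little, and we use $x\in\G$. The points of $G_t$ then satisfy $|\sum x_i|\leq s/2$, so that $\sum_{i<j}|x_{ij}|^2\geq3s^2/4$.

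Let $S$ be the set of these points lying in a uniformly random hemisphere. Two points are separated with probability between $|x_{ij}|^2/2\pi$ and $|x_{ij}|/2$. Hence the mean of $|S|(s-|S|)$ exceeds $0.11s^2$. With probability at least $1/5$, $S$ is therefore {\it balanced}, meaning that both sides contain at least $s/20$ points. Conditionally on this event, an edge of length $r$ is cut with probability at most $3r$.

Set $\vartheta=4^{-1/\e}/4B^2$. The function $r\log(K/\vartheta)$ is bounded and tends to $0$ with $r$. We may thus choose $t_0$ so large that
$$q^{4^t-1}\leq e^\e\exp\big(-3r\log(K/\vartheta)\big)\qquad(t\geq t_0).$$
Apply Jensen's inequality to the conditional mean of $\prod_{\rm cut}\vartheta/K$. For any diagram $H$ on these points it yields
$$(R_t)_H\leq e^{2\e s}\sum_{S\ {\rm balanced}}\vartheta^{k(S)}\prod_{\rm uncut\ edges}K,$$
where $k(S)$ is the number of cut edges. We may consequently replace $a(s,m)$ in (\ref{eq:W}) by
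$$e^{2\e s}\sum\binom s{s_1}\,2^{m+2k}\,k!\ \vartheta^k\,a(s_1,m_1)\,a(s_2,m_2),$$
summed over $k\geq0$, $s_1+s_2=s$ with $s_1,s_2\geq s/20$, and $m_1+m_2=m+2k$. Each summand is at most
$$\sqrt2\,(2B)^m(\Lambda e^\e)^s\ 4^{-k/\e}\binom s{s_1}M(4s_1-m_1)M(4s_2-m_2)M(2k).$$
If $k>\e s$, the factors from $4^{-k/\e}$ onwards are at most $2^{-s}M(4s-m)$. If $k\leq\e s$, they are at most $e^{-s\h(1/20)+o_\e n}M(4s-m)$ by (\ref{eq:entropy}). Since $0.9\,\h(1/20)>1/6$, we obtain
\begin{equation}\label{eq:W2}
W(t,s,m)\leq\Lambda^s\,e^{-n/6+o_\e n}\qquad(s\geq0.9\,n).
\end{equation}

\subsection*{Step 4: Conclusion}
Sum (\ref{eq:W1}) and (\ref{eq:W2}), separating $s<n/2$ from $s\geq n/2$, and let $\e\to0$. This gives
$$\limsup z_n^{1/n}\leq\max(\Lambda^{1/2},\Lambda e^{-1/6}),$$
so that $\Lambda=1$.

Given $\delta$, the same bounds now show that for small $\e$ the terms with $s\geq\delta n/2$ have exponentially small total weight. For $J\geq t_1$, every vertex of $G_J$ is a vertex of $G_t$. Theorem \ref{thm:rare} follows.\eop

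\section*{Part 2: The sum over primitive diagrams}
We fix three small constants $\kappa\gg\delta_1\gg\delta$ and then a large $J$, in this order, and let $n\to\infty$. Write $R=R_J$, and let $k_l$ and $r_l$ be the eigenvalues of $K_J$ and $R$. Thus $k_l+r_l=\lambda_l$ and $0\leq r_l\leq r_0\leq C4^{-J}$.

The high part of a coloured diagram is {\it small} if at most $\delta n$ vertices carry a high edge. A diagram is {\it thin} if it is simple and each of its components has at most one cycle. Thin diagrams are sparse.

\section{Localisation of the Gaussian field}
For a coloured diagram $D$, Wick's formula reads
\begin{equation}\label{eq:wick}
\sum_Gw_G(x)=\E\Big[w_D(x)\prod_{\rm legs}\varphi\Big],
\end{equation}
where $G$ runs over the closed diagrams obtained by adding low edges to $D$. Let $\xi_*$ be the constant function $2\sqrt{nk_0}$, and let $\Omega$ be the ball $|\xi-\xi_*|\leq\kappa\sqrt n$. Call $D$ {\it admissible} if its high part is sparse and at most $\delta_1n$ of its $n$ vertices carry an edge.

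\begin{prop}\label{prop:local}
$\displaystyle\sum_{D\ {\rm admissible}}\E\Big[1_{\xi\notin\Omega\cup-\Omega}\int_\G w_D\prod_{\rm legs}|\varphi|\Big]=o(M(4n)).$
\end{prop}
\pf There is $c_\kappa>0$, independent of $J$, with the following property. If $|\xi|=1$ and $\xi$ is at distance $\geq\kappa/8$ from the constants $\pm1$, then
$$\int\varphi^4\leq1-c_\kappa\qquad\hbox{or}\qquad\Big|\int x\,\varphi(x)^4\Big|\geq c_\kappa.$$
If not, there would be a sequence of such $\varphi$ approaching extremals $\pm f_p$ in $L^4$, with $\int xf_p^4\to0$. This forces $p\to0$. Then $|\langle\xi,1\rangle|\geq|\int\varphi|\to1$, a contradiction.

Suppose that $s\leq\delta_1n$ vertices of $D$ carry an edge, and that these carry $m$ legs. By Lemma \ref{lem:coloured} they contribute at most $\binom nsC_JC^sM(4s-m)|\xi|^m$. The other vertices contribute $\int\prod\varphi(x_i)^4$ over $|\sum x_i|\leq2\sqrt n+s$, which is at most $|\xi|^{4(n-s)}$.

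If $\xi/|\xi|$ is at distance $\geq\kappa/8$ from $\pm1$, this last bound improves by a factor $e^{-c'_\kappa n}$. In the first alternative above this is clear. In the second it is Hoeffding's inequality, provided $\delta_1\ll c_\kappa$.

Otherwise, $\xi\notin\Omega\cup-\Omega$ implies $\big||\xi|-2\sqrt n\big|>\kappa\sqrt n/4$. We then gain such a factor from the inequality $r^ke^{-r^2/2}\leq M(k)e^{-(r-\sqrt k)^2/2}$, with $k=4(n-s)+m$.

In both cases (\ref{eq:entropy}) bounds the total by $C_Jn^{C_J}e^{n\h(\delta_1)}C^{\delta_1n}e^{-c'_\kappa n}M(4n)$. This suffices when $\delta_1$ is small in terms of $\kappa$.\eop

\section{Trees and cycles}
On $\Omega$ we write
$$\xi=\xi_*+\xi',\qquad\zeta=K_J^{1/2}\xi',\qquad\psi=\frac\varphi{2\sqrt n}=k_0+\frac\zeta{2\sqrt n},$$
so that
\begin{equation}\label{eq:shift}
\tfrac12|\xi|^2=2nk_0+2\sqrt n\int\zeta+\tfrac12|\xi'|^2.
\end{equation}

\subsection{Generating functions}
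For bounded complex functions $\psi$ and $g$ on $S^4$, set
$$Q_N(\psi,g)=\frac1{N!}\sum_H\int R_H\ \prod_{i=1}^N\frac{g(x_i)}{16n}\ \prod_{\rm legs}2\sqrt n\,\psi,$$
where $H$ runs over the thin diagrams on $\{1,\dots,N\}$. A tree with $s$ vertices has $2s+2$ legs, and a connected diagram with one cycle has $2s$ legs. Since the integrals factorise over components,
$$\sum_NQ_N(\psi,g)=\exp\big(nV(\psi,g)+V_1(\psi,g)\big),$$
where $V$ counts trees, $V_1$ counts the other components, and neither depends on $n$.

Let $\|\eta\|_*=\max(\|\eta\|_4,2^{-J}\|\eta\|_\infty)$ and $T=(1-3R)^{-1}$. Brackets denote the bilinear $L^2$ pairing.

\begin{lem}\label{lem:trees}
There is an absolute $\kappa_0>0$ such that, for all large $J$, the series $V$ and $V_1$ converge absolutely and are bounded by $C$ for $\|\psi-k_0\|_*<\kappa_0$ and $\|g\|_\infty\leq2$. For $\epsilon=\|\eta\|_*+\|\omega\|_\infty<\kappa_0/2$,
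$$V(k_0+\eta,e^\omega)=1-2r_0+\int(\omega+4\eta)+\mathcal Q(\eta,\omega)+O(\epsilon^3)$$
uniformly in $J$, where
$$\mathcal Q(\eta,\omega)=6\langle\eta,T\eta\rangle+4\langle\eta,T\omega\rangle+\tfrac12\langle\omega,T(1+R)\omega\rangle.$$
Moreover $V_1(k_0,1)=\sum_{p\geq3}\tr(3R)^p/2p$.
\end{lem}
\pf There are at most $C^ss!$ diagrams with $s$ vertices and at most $s$ edges. When $2^{-J}\leq\kappa_0$, (\ref{eq:holder}) bounds the terms with $s$ vertices by $C^s(2\kappa_0)^{(2s-4)_+}$. This proves convergence, and Cauchy's estimates give the uniform remainder.

Let $u$ be the generating function of what can be attached to a half-edge, namely a leg or an edge leading to a tree. It satisfies $u=\psi+R(gu^3)$. Marking a leg or a vertex gives
$$\frac{\delta V}{\delta\psi}=4gu^3,\qquad\frac{\delta V}{\delta\log g}=gu^4.$$
A tree has one more vertex than edges, so $V=\int gu^4-2\langle gu^3,R\,gu^3\rangle$. Attaching trees to a cycle gives $V_1=\sum_{p\geq3}\tr(3R\,gu^2)^p/2p$.

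At $(k_0,1)$, $u$ is the least positive root of $u=k_0+r_0u^3$, which is $1$. Its first variation is $T(\eta+R\omega)$. Substituting in the two derivatives gives the expansion.\eop

\subsection{An upper bound}
Let $Q'_{n-s}(\psi)$ be $Q_{n-s}(\psi,1)$ with the integral restricted to $|\sum x_i|\leq2\sqrt n+s$.

\begin{lem}\label{lem:dom}
For $\xi\in\Omega$ and $0\leq s\leq n$,
$$e^{-|\xi|^2/2}\,Q'_{n-s}(|\psi|)\leq C^{s+1}n^{-1/2}e^{-n-|\xi'|^2/8}.$$
\end{lem}
\pf Let $\eta=\zeta/2\sqrt n$, and let $\omega(x)=\theta+v\cdot x$ be $-4$ times the projection of $\eta$ on the harmonics of degree $\leq1$. Then $\|\eta\|_*+\|\omega\|_\infty\leq C|\xi'|/\sqrt n\leq C\kappa$. The restriction on $\sum x_i$ gives
$$Q'_{n-s}(|\psi|)\leq e^{-\theta(n-s)+|v|(2\sqrt n+s)}\,Q_{n-s}(|\psi|,e^\omega).$$
The numbers $Q_N\,e^{-nV-V_1}$ at $(|\psi|,e^\omega)$ form a compound Poisson law in $N$. Isolated vertices contribute an independent Poisson summand of mean $n\int e^\omega\psi^4\geq cn$. Each probability is therefore at most $Cn^{-1/2}$.

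We have $|\psi|=k_0+\eta+2\psi_-$ and $\||\psi|-k_0\|_*\leq\|\eta\|_*$. Where $\psi<0$ we have $|\eta|\geq\max(1/2,\psi_-)$. Hence $\int\psi_-\leq8\|\eta\|_4^4$ and $\|\psi_-\|_2\leq2\|\eta\|_4^2$. The expansion in Lemma \ref{lem:trees} thus holds for $|\psi|$ with the same $\eta$ and a remainder of the same order.

In degrees $l\leq1$, $\mathcal Q$ has the coefficient $(8r_l-2)/(1-3r_l)\leq0$. In degrees $l\geq2$ we have $k_l/(1-3r_l)\leq\lambda_l\leq1/6$. Hence $n\mathcal Q\leq|\xi'|^2/4$. By (\ref{eq:shift}), the left hand side of the lemma is at most
$$C^{s+1}n^{-1/2}\exp\big(-n-\tfrac14|\xi'|^2+C\kappa|\xi'|^2+C|\xi'|\big).$$
It remains to take $\kappa$ small.\eop

\subsection{The limit at a fixed field}
A {\it short cycle} is a loop or a pair of parallel edges. A {\it marked component} is a connected coloured diagram with exactly one cycle, such that this cycle is short and contains a low edge, and all edges outside it are high. With $U=3gu^2$, marked components have the generating function
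$$V_2(\psi,g)=\tfrac12\tr(K_JU)+\tfrac14\tr(K_JUK_JU)+\tfrac12\tr(K_JURU).$$
Write $V_1^*$ and $V_2^*$ for the values at $(k_0,1)$. Then
\begin{equation}\label{eq:V12}
e^{V_1^*}=\prod_l\Big[\frac{e^{-3r_l/2-9r_l^2/4}}{\sqrt{1-3r_l}}\Big]^{d_l},\qquad V_2^*=\sum_ld_l\Big(\frac32k_l+\frac94(\lambda_l^2-r_l^2)\Big).
\end{equation}
Let $\mathcal D_k$ be the set of coloured diagrams on $\{1,\dots,n\}$ with small high part, having $k$ marked components, and whose other components are high and thin.

Let $\zeta_0,\dots,\zeta_5$ be the coordinates of $\zeta$ along the orthonormal functions $1,\sqrt5x_1,\dots,\sqrt5x_5$ on $S^4$. Let $p_\zeta(Y_0,Y)$ be the density on $\R\times\R^5$ of six independent Gaussians with means $2\zeta_a/(1-3r)$ and variances $(1+r)/(1-3r)$. Here $r=r_0$ for $a=0$ and $r=r_1$ otherwise.

\begin{lem}\label{lem:limit}
Fix $k$, $\xi'$ and a bounded continuous function $\Psi(y,\Theta)$. Then
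$$\frac{e^{(|\xi'|^2-|\xi|^2)/2}}{(4n-1)!!}\sum_{D\in\mathcal D_k}\int\Psi\,w_D\prod_{\rm legs}\varphi\ \longrightarrow\ \sqrt\pi\,\frac{(V_2^*)^k}{k!}\,e^{V_1^*+\frac32\langle\zeta,T\zeta\rangle}\int\Psi\Big(\frac Y{\sqrt5},\frac I5\Big)\,p_\zeta(0,Y)\,dY.$$
\end{lem}
\pf For large $n$ we have $\psi>0$, so all weights are positive. The Poisson number of isolated vertices has mean $(k_0^4+o(1))n>(1-\delta/2)n$. Dropping the condition that the high part be small thus causes an exponentially small error. By L\'evy's continuity theorem it suffices to treat $\Psi=\prod g(x_i)$, where
$$g=\exp\big(i\sqrt{5/n}\ v\cdot x+if(x)/n\big),$$
$v\in\R^5$, and $f$ is a real quadratic form. The sum over $D$ is then
$$\frac{n!\,(16n)^n}{2\pi\sqrt n}\int_{|\theta|\leq\pi\sqrt n}e^{-i\sqrt n\,\theta}\ \Big(\frac{V_2^k}{k!}\,e^{nV+V_1}\Big)\big(\psi,\,ge^{i\theta/\sqrt n}\big)\,d\theta.$$
All terms of the series are positive at $(\psi,1)$. Keeping only the loss in real part due to isolated vertices, we see that the integrand is at most its value at $(\psi,1)$ times $C_{v,f}\,e^{-c\theta^2}$.

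We may therefore pass to the limit using Lemma \ref{lem:trees} and (\ref{eq:shift}). After multiplication by $e^{n+(|\xi'|^2-|\xi|^2)/2}$, and with $\omega=i(\theta+\sqrt5\,v\cdot x)$, the integrand tends to
$$\frac{(V_2^*)^k}{k!}\exp\Big(V_1^*+\tfrac32\langle\zeta,T\zeta\rangle+i\!\int\! f+2\langle\zeta,T\omega\rangle+\tfrac12\langle\omega,T(1+R)\omega\rangle\Big).$$
The last two terms give the characteristic function of $p_\zeta$, and the integral over $\theta$ sets $Y_0=0$. Finally $n!\,(16n)^ne^{-n}/(4n-1)!!\sim\sqrt{\pi n}$.\eop

\section{Negligible diagrams}
Consider pairs $(D,U)$ of a coloured diagram on $\{1,\dots,n\}$ with sparse high part and a union $U$ of its components. We say that the pair has {\it type} $(s,\chi,\nu)$, with $\chi\geq0$, if the following hold:
\begin{itemize}
\item outside $U$, the diagram $D$ is high and thin;
\item $U$ has $s$ vertices and $s+\chi$ edges, hence $2s-2\chi$ legs;
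\item these legs lie in at most $\nu$ high components.
\end{itemize}

\begin{lem}\label{lem:type}
For $\xi\in\Omega$, the sum over the pairs of type $(s,\chi,\nu)$ satisfies
$$\frac{e^{-|\xi|^2/2}}{M(4n)}\sum\int_\G w_D\prod_{\rm legs}|\varphi|\ \leq\ C_J\,C^s\,\kappa^{(2s-2\chi-4\nu)_+}\Big(\frac sn\Big)^\chi e^{-|\xi'|^2/8}.$$
\end{lem}
\pf On $\Omega$, Lemma \ref{lem:coloured} applies to $|\varphi|$ with $\rho=4\sqrt n$ and $\vartheta=\kappa$. The sum is therefore at most
$$\binom ns\,C_JC^s\kappa^{(2s-2\chi-4\nu)_+}M(2s+2\chi)\,(16n)^{s-\chi}\cdot(n-s)!\,(16n)^{n-s}\,Q'_{n-s}(|\psi|).$$
Since $\chi\leq s$, we have $M(2s+2\chi)/s!\leq C^ss^\chi$. Now apply Lemma \ref{lem:dom} and Stirling's formula.\eop

Call a family of closed coloured diagrams {\it negligible} if the sum of the $\int_\G w_G$ over it is $o(M(4n))$.

\begin{prop}\label{prop:negl}
Fix $k$. Among the closed coloured diagrams with small sparse high part, the following families are negligible:
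\begin{enumerate}
\item[(a)] those whose high part is not thin;
\item[(b)] those with thin high part, counted once for each set of $k$ short cycles which forms, together with the high edges, a diagram having a component with more than one cycle;
\item[(c)] those with thin high part which are simple but not primitive.
\end{enumerate}
\end{prop}
\pf In case (c) there is a set $S$ with $2\leq|S|\leq n/2$ which at most four edges leave.

{\it Large cuts.} Suppose first that $|S|\geq\delta_1n/2$. Let $D$ consist of the high edges and the edges leaving $S$. These are carried by a set $U$ of $s\leq\delta n+8$ vertices, with $m$ legs. All other edges are low and lie inside $S$ or inside its complement. We sum over them using two independent fields $\varphi_1$ and $\varphi_2$. For fixed $S$, $U$ and $m$, Lemma \ref{lem:coloured} with $f=|\varphi_1|+|\varphi_2|$ gives the bound
$$C_JC^sM(4s-m)\ \E\Big[(|\xi_1|+|\xi_2|)^m\,|\xi_1|^{4|S\setminus U|}\,|\xi_2|^{4|S^c\setminus U|}\Big].$$
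Sum over $S$, $U$ and $m$. By (\ref{eq:field}) and (\ref{eq:entropy}), the total is at most $M(4n)\,e^{-n\h(\delta_1/2)+o_\delta n}$ for large $n$, where $o_\delta\to0$ with $\delta$. This is negligible when $\delta\ll\delta_1$.

{\it The remaining cases.} To each remaining diagram $G$ we attach a pair $(D,U)$, where $D$ is admissible and $G$ is obtained from $D$ by adding low edges.
\begin{itemize}
\item In case (a), $D$ is the high part and $U$ is the union of its components with more than one cycle. There are at most $\chi$ of these.
\item In case (b), $D$ consists of the high edges and the $k$ cycles, and $U$ is the union of the components of $D$ containing these cycles. It has $\chi\geq1$ and at most $2k$ high components. A given $D$ comes from at most $C_k$ sets of cycles.
\item In case (c), $D$ consists of the high edges and the edges inside $S$, and $U$ is the union of the high components meeting $S$. We have $e(S)\geq2|S|-2$, which forces $|S|\geq4$ as $G$ is simple. Each vertex of $U\setminus S$ accounts for a further edge, so $\chi\geq|S|-2\geq1$. A high component of $U$ carrying a leg of $D$ meets an edge leaving $S$, at an endpoint in $S$. So there are at most four such components.
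\end{itemize}
In every case the pair has type $(s,\chi,\chi+\nu_0)$ with $1\leq\chi\leq s\leq\delta_1n$ and $\nu_0=\max(2k,4)$. By (\ref{eq:wick}), Proposition \ref{prop:local} and Lemma \ref{lem:type}, the total weight divided by $M(4n)$ is at most
$$o(1)+C_{J,k}\sum_{1\leq\chi\leq s\leq\delta_1n}C^s\,\kappa^{(2s-6\chi-4\nu_0)_+}(s/n)^\chi.$$
Each term tends to $0$. It is bounded by $\kappa^{-4\nu_0}(C\kappa)^s$ if $\chi\leq s/6$, and by $(C\delta_1^{1/6})^s$ otherwise. Since $C$ is absolute, dominated convergence applies for small $\kappa$ and $\delta_1$.\eop

\section{The asymptotic formula}
Define the convergent product
$$\mathfrak D=\prod_{l\geq2}\Big[(1-3\lambda_l)\,e^{3\lambda_l+9\lambda_l^2/2}\Big]^{d_l}.$$

\begin{prop}\label{prop:density}
For every continuous $\Psi(y,\Theta)\geq0$ supported in $|y|\leq2$,
$$\frac1{(4n-1)!!}\sum_{G\in\Pn}\int\Psi\,K_G\ \longrightarrow\ \Big(\frac3{8\pi}\Big)^{5/2}\frac{e^{-15/2}}{\sqrt{\mathfrak D}}\int_{\R^5}\Psi\Big(\frac Y{\sqrt5},\frac I5\Big)\,dY.$$
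\end{prop}
\pf Sum over colourings. By Theorem \ref{thm:rare} we may assume that the high part is small, and it is then sparse by primitivity. By Proposition \ref{prop:negl} (a) and (c), we may sum instead over all simple closed diagrams with small thin high part.

Let $X(G)$ be the number of short cycles of $G$, and let
$$S_k=\frac1{(4n-1)!!}\sum_G\binom{X(G)}k\int\Psi\,w_G,$$
where $G$ runs over all closed diagrams with small thin high part. By Bonferroni's inequalities, our sum lies between any two consecutive partial sums of $\sum(-1)^kS_k$.

By Proposition \ref{prop:negl} (b) and (\ref{eq:wick}),
$$S_k=\frac1{(4n-1)!!}\ \E\sum_{D\in\mathcal D_k}\int\Psi\,w_D\prod_{\rm legs}\varphi+o(1).$$
Proposition \ref{prop:local} restricts $\xi$ to $\Omega\cup-\Omega$. The two balls contribute equally, as the number of legs is even. Take for $U$ the union of the marked components. Lemma \ref{lem:type} with $\chi=0$ and $\nu=2k$, summed over $s$, then dominates the integrand in $\xi'$. Hence Lemma \ref{lem:limit} gives $\lim S_k=S\,(V_2^*)^k/k!$, where
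$$S=2\sqrt\pi\,e^{V_1^*}\int\Psi\Big(\frac Y{\sqrt5},\frac I5\Big)\ \E\Big[e^{\frac32\langle\zeta,T\zeta\rangle}p_\zeta(0,Y)\Big]\,dY$$
and $\zeta$ has covariance $K_J$. The limit we want is $Se^{-V_2^*}$.

The expectation factorises over harmonics. A harmonic of degree $l\geq2$ gives $\sqrt{(1-3r_l)/(1-3\lambda_l)}$. For one of degree $l\leq1$, completing the square shows that the integrand is
$$\sqrt{\frac{1-3r_l}{2\pi(1+r_l)}}\ \exp\Big(\frac32Y_a^2-\frac{(\zeta_a-2Y_a)^2}{2(1+r_l)}\Big),$$
whose mean is
$$\sqrt{\frac{1-3r_l}{2\pi(1+\lambda_l)}}\ \exp\Big(\frac32Y_a^2-\frac{2Y_a^2}{1+\lambda_l}\Big).$$
This last exponential equals $1$, because $Y_0=0$ and $\lambda_1=1/3$.

Multiplying by $e^{V_1^*-V_2^*}$ from (\ref{eq:V12}) removes every $r_l$. Degree $0$ leaves $(4\pi)^{-1/2}e^{-15/4}$, degree $1$ leaves $(3/8\pi)^{5/2}e^{-15/4}$, and the other degrees leave $\mathfrak D^{-1/2}$.\eop

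\noindent{\bf Proof of Theorem \ref{thm:main}:} By Proposition \ref{prop:gauge}, for large $n$ the indicator function of $b(x)\in B_n$ lies between two test functions $\Psi$. At $\Theta=I/5$, both can be taken arbitrarily close in $L^1$ to the indicator function of $|y|\leq4/5$. This is the ball $|Y|\leq4/\sqrt5$, whose volume is equivalent to $(16n/5)^{5/2}\,{\rm vol}\,B_n$. Propositions \ref{prop:gauge} and \ref{prop:density} thus give
$$\frac1{(4n-1)!!}\sum_{G\in\Pn}\widehat P(G)\ \sim\ 3\pi^2\Big(\frac{6n}{5\pi}\Big)^{5/2}\frac{e^{-15/2}}{\sqrt{\mathfrak D}}=3\sqrt{\frac2\pi}\ \frac{e^{-13/4-3\gamma}}{\A^6}\ n^{5/2},$$
using the value of $\mathfrak D$ from the Appendix. By Stirling's formula,
$$\frac{(4n-1)!!}{n!\,24^n}\Big(\frac32\Big)^n\sim\frac{n!}{\sqrt2\,\pi n}.$$
Inserting this in (\ref{eq:aut}) yields $\beta^{\rm prim}_{n-2}\sim144\,\pi^{-3/2}e^{-13/4-3\gamma}\A^{-6}\,n!\,n^{5/2}$. Finally $n!\,n^{5/2}\sim(L+1)!\,(L+1)^{7/2}$.\eop

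\begin{rk}\rm The following heuristic, which is not used above, suggests where the factor $\sqrt e$ comes from. Allowing double edges would formally multiply the sum by $\exp(\frac94\tr K^2)$. In dimension $d$,
$$\tr K^2=\frac{\Gamma(2-d/2)\,\Gamma(d/2)\,\Gamma(d/2+1)^2}{\Gamma(d)}=\frac4{3(4-d)}-\frac29+O(4-d).$$
Minimal subtraction keeps the finite part, and $\exp(-\frac94\cdot\frac29)=e^{-1/2}$.
\end{rk}

\section*{Appendix: Two constants}
\subsection*{The constant in Proposition \ref{prop:gauge}}
Let $d\sigma=\frac{8\pi^2}3d\mu$ be the surface measure. The image of the measure $(|x_{12}||x_{13}||x_{23}|)^{-4}\prod_{i=1}^3d\sigma(x_i)/\pi^2$ under $b$ is invariant, hence a constant multiple of the hyperbolic volume. We compute this constant at $o$.

The fibre $\Sigma=b^{-1}(o)$ consists of the triples with sum zero, for which $|x_{ij}|^2=3$. On $\Sigma$, the Hessian $\mathcal H=\sum(I-x_ix_i^t)$ of $F_x$ has eigenvalues $\frac32,\frac32,3,3,3$. To first order $b=\mathcal H^{-1}\sum x_i$, and the map $x\mapsto\sum x_i$ has Jacobian $\sqrt{\det\mathcal H}$. By the coarea formula the constant is $\pi^{-6}\,3^{-6}\sqrt{\det\mathcal H}\ {\rm vol}\,\Sigma$.

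Now $\Sigma$ is the seven dimensional manifold of orthonormal $2$-frames in $\R^5$, with its induced metric multiplied by $3/2$. Hence ${\rm vol}\,\Sigma=(3/2)^{7/2}\sqrt2\cdot\frac{8\pi^2}3\cdot2\pi^2$, and the constant equals $1/3\pi^2$.

\subsection*{The product $\mathfrak D$}
We have
$$\log\mathfrak D=\lim_{N\to\infty}\sum_{l=2}^N\Big[d_l\log\frac{(l-1)(l+4)}{(l+1)(l+2)}+(2l+3)+\frac3{l+1}+\frac3{l+2}\Big].$$
As polynomials in $j$, $d_{j+1}+d_{j-4}-d_{j-1}-d_{j-2}=12j$. The logarithms therefore add up to
$$12\sum_{j\leq N}j\log j+\log\frac{2^43^5}{5^5}+E_N,$$
where
\begin{align*}
E_N={}&-d_{N+1}\log N+(d_{N-3}-d_{N-1}-d_N)\log(N+1)+(d_{N-2}-d_N)\log(N+2)\\
&+d_{N-1}\log(N+3)+d_N\log(N+4).
\end{align*}
Since the limit exists, it is the sum of the constant terms of the expansions in powers of $N$ and $\log N$. The constant term of $\sum j\log j$ is $\log\A$, by the definition of $\A$. That of $E_N$ is $13/2$, that of $\sum(2l+3)$ is $-5$, and that of the harmonic sums is $6\gamma-10$. Hence
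$$\mathfrak D=16\,(3/5)^5\,\A^{12}\,e^{6\gamma-17/2}.$$

\begin{thebibliography}{MNRS}
\bibitem[Ba]{Ba} P.-H. Balduf, {\it Statistics of Feynman amplitudes in $\phi^4$-theory}, JHEP {\bf 11} (2023) 160
\bibitem[BE]{BE} G. Bianchi, H. Egnell, {\it A note on the Sobolev inequality}, J. Funct. Anal. {\bf 100} (1991) 18--24
\bibitem[BF]{BF} M. Borinsky, A. Favorito, {\it Feynman integrals at large loop order and the log-$\Gamma$ distribution}, preprint (2025)
\bibitem[Bl]{Bl} B. Bollob\'as, {\it A probabilistic proof of an asymptotic formula for the number of labelled regular graphs}, European J. Combin. {\bf 1} (1980) 311--316
\bibitem[Bo1]{Bo1} M. Borinsky, {\it Renormalized asymptotic enumeration of Feynman diagrams}, Ann. Physics {\bf 385} (2017) 95--135
\bibitem[Bo2]{Bo2} M. Borinsky, {\it Tropicalized quantum field theory and global tropical sampling}, preprint (2025)
\bibitem[Br]{Br} S. Breen, {\it Leading large order asymptotics for $(\phi^4)_2$ perturbation theory}, Comm. Math. Phys. {\bf 92} (1983) 179--194
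\bibitem[BT]{BT} P.-H. Balduf, J. Th\"urigen, {\it Primitive asymptotics in $\phi^4$ vector theory}, preprint (2024)
\bibitem[CR]{CR} C. de Calan, V. Rivasseau, {\it Local existence of the Borel transform in Euclidean $\Phi^4_4$}, Comm. Math. Phys. {\bf 82} (1981) 69--100
\bibitem[DE]{DE} A. Douady, C. Earle, {\it Conformally natural extension of homeomorphisms of the circle}, Acta Math. {\bf 157} (1986) 23--48
\bibitem[DFR]{DFR} F. David, J. Feldman, V. Rivasseau, {\it On the large order behavior of $\Phi^4_4$}, Comm. Math. Phys. {\bf 116} (1988) 215--233
\bibitem[FMRS]{FMRS} J. Feldman, J. Magnen, V. Rivasseau, R. S\'en\'eor, {\it Bounds on completely convergent Euclidean Feynman graphs}, Comm. Math. Phys. {\bf 98} (1985) 273--288
\bibitem[H]{H} K. Hepp, {\it Proof of the Bogoliubov--Parasiuk theorem on renormalization}, Comm. Math. Phys. {\bf 2} (1966) 301--326
\bibitem[KP]{KP} M. Kompaniets, E. Panzer, {\it Minimally subtracted six-loop renormalization of $O(n)$-symmetric $\phi^4$ theory and critical exponents}, Phys. Rev. D {\bf 96} (2017) 036016
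\bibitem[La]{La} G. Laman, {\it On graphs and rigidity of plane skeletal structures}, J. Engrg. Math. {\bf 4} (1970) 331--340
\bibitem[Lb]{Lb} E. Lieb, {\it Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}, Ann. of Math. {\bf 118} (1983) 349--374
\bibitem[Li]{Li} L. Lipatov, {\it Divergence of the perturbation-theory series and the quasi-classical theory}, Sov. Phys. JETP {\bf 45} (1977) 216--223
\bibitem[Ln]{Ln} P.-L. Lions, {\it The concentration-compactness principle in the calculus of variations. The limit case, part 1}, Rev. Mat. Iberoamericana {\bf 1} (1985) 145--201
\bibitem[MNRS]{MNRS} J. Magnen, F. Nicol\`o, V. Rivasseau, R. S\'en\'eor, {\it A Lipatov bound for $\Phi^4_4$ Euclidean field theory}, Comm. Math. Phys. {\bf 108} (1987) 257--289
\bibitem[MR]{MR} J. Magnen, V. Rivasseau, {\it The Lipatov argument for $\phi^4_3$ perturbation theory}, Comm. Math. Phys. {\bf 102} (1985) 59--88
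\bibitem[MWB]{MWB} A. McKane, D. Wallace, O. de Alcantara Bonfim, {\it Non-perturbative renormalisation using dimensional regularisation: applications to the $\epsilon$ expansion}, J. Phys. A {\bf 17} (1984) 1861--1876
\bibitem[P]{P} S. Paycha, {\it Renormalised iterated integrals of symbols with linear constraints}, arXiv preprint (2007)
\bibitem[Sc]{Sc} O. Schnetz, {\it Quantum periods: a census of $\phi^4$-transcendentals}, Commun. Number Theory Phys. {\bf 4} (2010) 1--47
\bibitem[Sn]{Sn} T. Spencer, {\it The Lipatov argument}, Comm. Math. Phys. {\bf 74} (1980) 273--280
\bibitem[Sp]{Sp} E. Speer, {\it Analytic renormalization}, J. Math. Phys. {\bf 9} (1968) 1404--1410
\end{thebibliography}
\end{document}
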